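# The Bernstein theorem for Willmore graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth entire Willmore graph in $\mathbb R^3$ is a plane, with no assumption on energy, curvature, slope, growth or symmetry. More generally, a complete simply connected Willmore surface that projects injectively to a plane is a plane or a cylinder over the free elastica.

## 1. Introduction

Let $x:\Sigma\to\mathbb R^3$ be a connected immersed surface with unit normal $n$, second fundamental form $A=-dn$, mean curvature $H=\frac12\operatorname{tr}A$ and trace-free part $\mathring A$. It is *Willmore* if
$$LH=0,\qquad L:=\Delta+|\mathring A|^2 .$$

Minimal surfaces are Willmore, and entire minimal graphs are planes by Bernstein's theorem. Whether entire Willmore graphs are planes has remained open; see [CLi, Wu]. It is known under each of the following extra hypotheses:

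- $\int|A|^2<\infty$, or the function depends on one variable (Chen–Lamm [CL]);
- $\int H^2<\infty$ (Luo–Sun [LS]);
- radial symmetry (Chen–Li [CLi]);
- bounded slope together with nonnegative Gauss curvature (Wu [Wu]);
- $\limsup_{|x|\to\infty}|x||A|$ is sufficiently small (Li–Yin [LY], 2026).

Li [Li] extended the case $\int|A|^2<\infty$ to complete embeddings of $\mathbb R^2$. We settle the problem in general.

**Theorem A.** *If the graph of a smooth function $u:\mathbb R^2\to\mathbb R$ is Willmore, then $u$ is affine.*

There is a borderline example. Consider a complete plane curve whose curvature $\kappa\not\equiv0$ solves $\kappa''+\frac12\kappa^3=0$. Then $\kappa$ is periodic with simple zeros, and in the Frenet frame the vector $\frac12\kappa^2T+\kappa'N$ is constant. So the curve is the graph of a continuous periodic function over an *axis* parallel to this vector. Its tangent is perpendicular to the axis exactly at the inflection points. We call the curve an *elastica*, and its product with a line an *elastic cylinder*. This cylinder is a smooth Willmore surface and a continuous entire graph [Wu]. It is the only exception.

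**Theorem B.** *Let $\Sigma$ be a complete simply connected Willmore surface on which $\pi=(x_1,x_2)$ is injective. Then $\Sigma$ is a plane or an elastic cylinder.*

The Gauss image of an elastic cylinder contains two antipodal points, so Theorem B implies Theorem A.

**Method.** We start from an idea that Marque and Martino [MM, §3.4] use to study umbilic curves, and which they credit to Dall'Acqua and Schätzle in the rotationally symmetric case. The component $Hx_3+n_3$ of the conformal Gauss map solves the same linear equation as $H$, so its values along a curve can force global rigidity.

On a graph, this component is nonnegative wherever $H=0$. Hence a conserved current crosses the nodal set of $H$ in one direction only. Where the surface resembles an elastic cylinder, we show that the crossing flux cannot escape to infinity (§3). We classify the blow-up limits with no crossing flux (§5). A counting argument (§4) then joins these facts (§6). The selection of a non-model point of almost maximal curvature is borrowed from Perelman [Pe, §12].

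## 2. Preliminaries

Balls and distances are intrinsic unless stated otherwise. Willmore surfaces are real-analytic, and a bound on $|A|$ in a ball gives interior bounds on all derivatives of $A$.

If $H\not\equiv0$, the nodal set $Z=\{H=0\}$ consists of regular curves, apart from isolated critical zeros. At a zero of order $m$, exactly $m$ nodal curves cross, with distinct tangents.

Write $x_e=x\cdot e$, $n_e=n\cdot e$ and $\nu=n_3$. In Theorem B the injective map $\pi$ has constant local degree, so we may assume $\nu\ge0$.

### 2.1 Currents

The identities $\Delta x=2Hn$ and $\Delta n=-2\nabla H-|A|^2n$ show that
$$Y_e=Hx_e+n_e,\qquad Y_0=\tfrac12H|x|^2+x\cdot n$$
solve $Lf=0$. Together with $H$, they span the components of the conformal Gauss map [Br].

For a solution $f$, the field $V_f=f\nabla H-H\nabla f$ is divergence free. Let $S_f$ be a local stream function: its increment along a path is the flux of $V_f$ across the path. Where $H\ne0$ we have $V_f=-H^2\nabla(f/H)$. Thus $S_f$ is constant only if $f=cH$, and
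$$\mathcal PS_f=0,\qquad \mathcal P:=\Delta-2H^{-1}\nabla H\cdot\nabla. \tag{1}$$
Along a nodal curve, $dS_f=\pm f|\nabla H|\,ds$.

For $f=Y_e$ we obtain Rivière's conserved current [Ri],
$$V_e=n_e\nabla H+H\mathring A\nabla x_e. \tag{2}$$
Let $\Phi$ be compactly supported and Lipschitz up to the boundary on each of $\{\pm H>0\}$, with traces $\Phi_\pm$ on $Z$. The divergence theorem gives
$$\int_Z(\Phi_++\Phi_-)\,n_e|\nabla H|\,ds=-\int_\Sigma\operatorname{sgn}(H)\,V_e\cdot\nabla\Phi. \tag{3}$$

When $\nu\ge0$, we call the measure $\mu=\nu|\nabla H|\,ds$ on $Z$ the *crossing flux*. We set $\mu=0$ if $H\equiv0$.

### 2.2 Two rigidity lemmas

**Lemma 1.** *Let $\Sigma$ be Willmore with $\nu\ge0$. If $\Sigma$ is complete and $H$ does not change sign, then $\Sigma$ is a plane. If $H$ does not change sign on a relatively compact ball $B_r(p)$, then $r|A(p)|+r^2|\nabla A(p)|\le C$.*

*Proof.* By the strong maximum principle, $H\equiv0$ or $H$ has no zero. In the first case, use Osserman's theorem [Os]: a complete minimal surface whose normals omit an open set is a plane.

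In the second case we argue as in [LM, Appendix A]. Fischer-Colbrie and Schoen [FS, Corollary 3] proved that for a complete conformal metric on the disc, $\Delta f-cKf+Pf=0$ has no positive solution if $c\ge1$ and $P\ge0$. Since $|\mathring A|^2=2H^2-2K$, the universal cover of $\Sigma$ is not conformally a disc. The positive superharmonic function $|H|$ is therefore constant. Then $\mathring A=0$ and $\Sigma$ is a sphere, contradicting $\nu\ge0$.

If the bound for $|A|$ failed, rescaling at maximum points of $|A|\operatorname{dist}(\cdot,\partial B_r)$ would give a complete nonflat limit contradicting the first assertion. Interior estimates then bound $\nabla A$. ∎

A connected curve of regular zeros of $H$ is *fluxless* if $\nu=0$ on it.

**Lemma 2.** *Let $\Sigma$ be Willmore with $\nu\ge0$ and $H\not\equiv0$.*

*(a) On a fluxless curve $\Gamma$ we have $A=0$. The curve lies in a vertical plane $\Pi$ tangent to $\Sigma$ along $\Gamma$. Near each point of $\Gamma$, the surface has points on both sides of $\Pi$. The horizontal coordinate of $\Pi$ is monotone along $\Gamma$.*

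*(b) Let $\Gamma$ be a straight regular nodal curve on which $A=0$, and let $\mathcal R$ be the half-turn about it. Near $\Gamma$ there is an isometric involution $\sigma$ with*
$$x\circ\sigma=\mathcal Rx,\qquad n\circ\sigma=-d\mathcal R(n),\qquad H\circ\sigma=-H.$$
*If a solution $f$ vanishes on $\Gamma$, then $f$ and $S_f-S_f|_\Gamma$ are odd under $\sigma$. If $\Gamma$ is vertical, then $\nu\equiv0$.*

*(c) If $\mu=0$, then $H$ has no critical zeros.*

*Proof.* (a) On $\Gamma$ the vector $e_3$ is tangent and $\nu$ is minimal, so $Ae_3=-\nabla\nu=0$. Since $H=0$, we get $A=0$. Hence $n$ is constant along $\Gamma$, which gives $\Pi$.

Locally $\Sigma$ is the graph over $\Pi$ of $\varphi=br^3$, where $r$ is signed distance to $\Gamma$ in $\Pi$. Here $b\neq0$ because $\nabla H\ne0$. The condition $\nu\ge0$ prevents $\partial_3r$ from changing sign along $\Gamma$, which is the asserted monotonicity.

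(b) Write $\Sigma$ as a graph $\varphi(r,y)$ over its tangent plane along $\Gamma=\{r=0\}$. The Willmore graphs $\varphi(r,y)$ and $-\varphi(-r,y)$ agree to third order on $\Gamma$. They coincide by Cauchy–Kovalevskaya uniqueness. Likewise $f+f\circ\sigma$ has zero Cauchy data, so $f$ is odd. Thus $V_f$ is invariant, and its stream function is odd because $\sigma$ reverses orientation. If $\Gamma$ is vertical, then $\nu$ is both odd and nonnegative.

(c) At a zero of order $m$, write $\Sigma$ as a graph over its tangent plane. The leading homogeneous term has degree $k\le m+2$. By (a), $k\geq 3$ and the Hessian of this term vanishes on $m$ distinct lines. The term is therefore divisible by the cubes of $m$ pairwise nonproportional linear forms. So $3m\le m+2$, and $m=1$. ∎

### 2.3 Limits

For a nonflat surface as in Theorem B, define the curvature radius
$$a(p)=\sup\{r:|A|\le1/r\text{ on }B_r(p)\}. \tag{4}$$
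It is positive, finite and $1$-Lipschitz. If $g$ is the induced metric, then $\hat g=a^{-2}g$ is complete. Denote its distance and balls by $\hat d$ and $\hat B$. We have
$$|\log a(p)-\log a(p')|\le\hat d(p,p'),\qquad |\nabla^jA|\le C_ja^{-1-j}. \tag{5}$$

Take any sequence of such surfaces with base points, translated and scaled so that $x=0$ and $a=1$ at the base point. By (5) and the usual local graph argument, a subsequence converges smoothly on $\hat g$-balls of every radius. The functions $a$ converge locally uniformly.

Let $\mathcal G$ be the class of all limits $(\Sigma,a)$, with their translates and dilates. It contains the original surfaces and, by a diagonal argument, is closed under the same limiting procedure. Its members are $\hat g$-complete. They need not be *complete*, a word we reserve for $g$. They have the following properties.

**(G1)** The function $a$ is $1$-Lipschitz, (5) holds, and $|A|\le1/a(p)$ on $B_{a(p)}(p)$. Formula (4) holds whenever $B_{2a(p)}(p)$ is relatively compact. In particular, if $\inf a>0$, then $\Sigma$ is complete and nonflat with bounded curvature.

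**(G2)** We have $\nu\ge0$, and on compact sets $\pi$ is a smooth limit of injective maps. Hence $\int_{\pi^{-1}(U)}\nu\le\operatorname{area}(U)$ for every disc $U\subset\mathbb R^2$.

**(G3)** The stream functions of $Y_e$ and $Y_0$ are single-valued, because their periods vanish on the simply connected approximating surfaces.

## 3. Almost elastic regions

Let $\varepsilon>0$ be small. A point $p\in\Sigma\in\mathcal G$ is *good* if the following holds after scaling to $a(p)=1$. There is an elastic cylinder with a point $p_0$ of curvature radius $1$, such that a neighbourhood of $p$ is a normal graph over the open ball $B_{1/\varepsilon}(p_0)$, with $C^{10}$ norm at most $\varepsilon$ and with $p$ over $p_0$. Other points are *bad*.

Limits of good points are good. Conversely, if a normalized limit coincides with an elastic cylinder on a full ball of radius $2/\varepsilon$ about the base point, then the approximating base points are eventually good.

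In this section, $C$, $c$ and the constants in $\asymp$ are independent of $\varepsilon$.

A *good arc* is a nodal curve $\Gamma$ consisting of good points, parametrized by $\hat g$-arclength $t\in I$. Closed curves are parametrized periodically. The *cross-section* at $t$ is the geodesic perpendicular to $\Gamma$ at $\Gamma(t)$, continued in both directions until it meets $Z$ again.

The cross-sections define an immersed *double strip* $[-1,1]\times I$, with coordinates $(s,t)$. Here $s$ is proportional to length on each half and $\operatorname{sgn}H=\operatorname{sgn}s$. The curves $s=\pm1$ are the *neighbours* of $\Gamma$. We take stream functions on this rectangle.

Put $a(t)=a(\Gamma(t))$. Comparison with the model gives the following facts.

- The cross-section has length $\asymp a(t)$. On it, $a\asymp a(t)$ and $|\mathring A|^2H^2+2|\nabla H|^2\asymp a(t)^{-4}$.
- The Euclidean distance from $\Gamma(t)$ to the tangent plane at either end of the cross-section is $\asymp a(t)$.
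- The curvature radius of the model is constant along rulings. So, for some $\delta=\delta(\varepsilon)>0$ tending to $0$ with $\varepsilon$,
$$a(t)\le2e^{\delta|t-t'|}a(t'). \tag{6}$$

**Lemma 3.** *There is $\lambda>0$ such that the following holds for small $\varepsilon$. Let $S$ be a stream function on one half of a double strip, with $I=\mathbb R$ or $[0,\infty)$, and suppose $S=O(e^{\lambda|t|})$. If $|S|\le Be^{\lambda|t-t_0|}$ on the boundary of this half, then $|S|\le CB$ for $|t-t_0|\le2$.*

*Proof.* Fix $t_1$ and scale to $a(t_1)=1$. Let $x_0$ lie on the cross-section at $t_1$. For $T\ge1$ and $\varepsilon\le\varepsilon(T)$, on the portion $|t-t_1|\le T$ we have
$$\mathcal P|H|=-\frac{|\mathring A|^2H^2+2|\nabla H|^2}{|H|}\le-\frac c{|H|},\qquad \big|\mathcal P|x-x_0|^2\big|\le\frac{CT}{|H|}.$$
So, for a small absolute $c'>0$,
$$W=|H|+c'T^{-1}|x-x_0|^2\quad\text{satisfies}\quad\mathcal PW<0. \tag{7}$$
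Moreover $W\le C$ at $t=t_1$, and $W\ge cT$ at $|t-t_1|=T$.

Fix $T$ large and put $M(t)=\max_s|S(s,t)|$. By (1) and the maximum principle,
$$M(t_1)\le b(t_1)+\tfrac12\max_{|t-t_1|\le T}M(t),$$
where $b(t_1)$ is the maximum of $|S|$ over boundary points of the whole half-strip with $|t-t_1|\le T$. Choose $\lambda$ with $e^{\lambda T}=3/2$ and iterate. The remainder tends to zero, and the boundary terms form a convergent geometric series. ∎

From now on $2\delta\le\lambda$. We have $|V_e|\le Ca^{-2}$ for unit $e$, and similarly $|V_{Y_0}|\le C|x|a^{-2}$. By (6), the stream functions of $Y_e$ and $Y_0$ therefore satisfy the growth hypothesis of Lemma 3.

**Lemma 4.** *Let $\Gamma$ be a good arc with $I=\mathbb R$. Suppose that $\Gamma$ and a neighbour $\Gamma'$ are fluxless, with planes $\Pi$ and $\Pi'$. Then $\Gamma$ is straight.*

*If the planes are not parallel, then $\Gamma$ is a horizontal open ray with endpoint on $\Pi\cap\Pi'$, and $\Gamma'$ lies at the same height. With that endpoint as origin, $S_{Y_0}$ takes different constant values on $\Gamma$ and $\Gamma'$.*

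*Proof.* If the planes are parallel, take them normal to $e_1$ and put $(f_1,f_2)=(Y_3,Y_2)$. Otherwise put the origin on the vertical line $\Pi\cap\Pi'$, and take $(f_1,f_2)=(Y_3,Y_0)$.

In both cases $f_1$ and $f_2$ vanish on $\Gamma\cup\Gamma'$, so their stream functions are constant on each curve. Some nontrivial combination $\alpha f_1+\beta f_2$ has a stream function vanishing on both. By Lemma 3 with $B=0$, this combination is a multiple of $H$.

Since $A=0$ on the two curves, the quotients $Y_3/H$, $Y_2/H$ and $Y_0/H$, in the cases where they are used, have boundary values $x_3$, $x_2$ and $|x|^2/2$. In the parallel case, $\Gamma$ is therefore straight.

In the other case, $\alpha x_3+\beta|x|^2/2$ is constant on $\Gamma\cup\Gamma'$. Since $a(t)\asymp\operatorname{dist}(\Gamma(t),\Pi')$ and $I=\mathbb R$, the curve $\Gamma$ avoids $\Pi\cap\Pi'$, and each of its ends either has infinite length or tends to that line. If $\beta\ne0$, then $\Gamma$ is a full semicircle with vertical diameter. This contradicts the monotonicity in Lemma 2(a). So $\beta=0$, and $\Gamma$ is a horizontal ray.

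Finally, if $S_{Y_0}$ had equal values on the two curves, we could have taken $(\alpha,\beta)=(0,1)$, which we have just excluded. ∎

For a function $S$ on a double strip, write
$$[S](t)=S(1,t)-2S(0,t)+S(-1,t).$$

**Lemma 5.** *Suppose good arcs with $I=[0,2]$, scaled to $a(1)=1$, converge to a straight arc on which $A=0$. Let $S_k$ be stream functions of solutions $f_k$ on their double strips. Suppose the $S_k$ are uniformly bounded, and their oscillation on each of the three nodal arcs tends to zero. Then $[S_k](1)\to0$.*

*Proof.* We first show that $f_k$ subconverges in the interior, modulo multiples of $H$. We omit the index $k$; all bounds are uniform.

Interior estimates for (1) bound $\nabla(f/H)$ locally on each open half. Choose constants $c_\pm$ so that $\tilde f=f-c_\pm H$ is locally bounded on $\{\pm H>0\}$. Near $\Gamma$, use orthogonal coordinates $(r,y)$ with $r=H$. Then
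$$r\partial_r\tilde f-\tilde f=b\,\partial_yS,$$
with $b$ uniformly smooth. For a test function $\psi(y)$, the integral $h(r)=\int\tilde f\psi\,dy$ satisfies
$$|(h/r)'|\le Cr^{-2}\|\psi\|_{C^1}.$$
Integrating towards $r=0$ from either side gives $|h|\le C\|\psi\|_{C^1}$. So $\tilde f$ is bounded as a distribution.

Now $L\tilde f=(c_--c_+)|\nabla H|\,ds|_\Gamma$, so $c_+-c_-$ is bounded. Thus $f-c_+H$ is a solution that is bounded as a distribution. By elliptic estimates it subconverges smoothly in the interior.

The limit stream function $S$ is constant on the middle arc, so the limit solution vanishes there. By Lemma 2(b) and analyticity,
$$S(s,1)+S(-s,1)=2S(0,1)\qquad(|s|<1).$$
Let $x_0$ be either endpoint of the cross-section at $t=1$. The barrier (7) with $T=1$ gives $|S_k-S_k(x_0)|\le o(1)+CW$ on the corresponding half. Since $W(x_0)=0$, the identity passes to the endpoints. ∎

Let $F_\pm(t)$ be the flux of $V_{e_3}$, in the direction of increasing $t$, through the half of the cross-section where $\pm H>0$. Define
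$$D=F_+-F_-=\pm[S_{Y_3}].$$
Reversing the arc changes the sign of $D$. On $Z$, the field $V_{e_3}=\nu\nabla H$ points into $\{H>0\}$. Hence, for $t<t'$,
$$D(t')-D(t)=\mu_{-1}+2\mu_0+\mu_1\ge0,\qquad |D(t)|\le C/a(t). \tag{8}$$
Here $\mu_s$ is the crossing flux of $\{s\}\times[t,t']$. It equals the variation of $S_{Y_3}$ on that arc.

**Proposition 6.** *If $\varepsilon$ is small enough, then $D\le0$ on every good arc with $I=[0,\infty)$. Consequently, for every $\eta>0$ there is $\ell$ such that $D(0)\le\eta/a(0)$ on every good arc with $I=[0,\ell]$.*

*Proof.* Write $S=S_{Y_3}$, and suppose that $D$ is positive somewhere.

*Case 1: $D$ is bounded.* By (8), the three curves have finite crossing flux and $a(t)$ is bounded above. By Lemma 3, $S$ is bounded.

Take a normalized limit at $\Gamma(t_k)$, with $t_k\to\infty$. Normalizing multiplies flux by the bounded factor $a(t_k)$. So the limit is a fluxless good arc over $\mathbb R$ with fluxless neighbours. It is straight by Lemma 4.

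On the rescaled surfaces, the original function $S$ is the stream function of a multiple of $Y_3$. Lemma 5 gives $D(t_k)\to0$. This is impossible because $D$ is nondecreasing and somewhere positive.

*Case 2: $D\to\infty$.* Suppose this occurs for a sequence $\varepsilon_k\to0$, and put $\delta_k=\delta(\varepsilon_k)$. On the $k$-th arc, choose $T_k$ with
$$D(T_k)>|D(0)|+\max_s|S(s,0)|.$$
By (6) and (8), $e^{-2\delta_kt}D(t)$ attains its maximum over $[T_k,\infty)$ at some $t_k$. On the boundary of each half-strip, (8) then gives
$$|S|\le2D(t_k)e^{2\delta_k|t-t_k|}.$$

By Lemma 3, $S/D(t_k)$ is uniformly bounded for $t\in[t_k,t_k+2]$. Its oscillation on each of the three arcs over this interval is at most $e^{4\delta_k}-1\to0$. The rescaled surfaces converge to an elastic cylinder. Lemma 5 gives $D(t_k+1)/D(t_k)\to0$, contradicting (8).

If the last assertion failed, a limit as $\ell\to\infty$ would contradict the first. ∎

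**We now fix $\varepsilon$.** Later constants may depend on it.

## 4. Counting bad points

Let $\Sigma\in\mathcal G$ be complete and have bad points. Choose a maximal set of bad points with mutual $\hat d$-distances at least $1/10$, and call them *centres*. By (5), the $\hat g$-balls of any fixed radius about the centres have bounded overlap.

A bad point $p$ is *$J$-terminal* if no bad point of $\hat B_J(p)$ has $a\le a(p)/2$.

Fix $J$. For a centre $o$, let $N(R)$ be the number of centres in $B_R(o)$. Let $m(R)$ be the sum of $1/a$ over these centres, and $m_*(R)$ the same sum over the $J$-terminal ones.

**Lemma 7.** *There is no constant $C_0$ with the following property: for every $\eta>0$ there is $C_\eta$ such that, for all centres $o$ and all $R\ge a(o)$,*
$$m_*(R)\le\eta\,m(C_0R)+C_\eta\,N(C_\eta R)/R. \tag{9}$$

*Proof.* Call a centre $p$ *heavy* if $\int_{\hat B_k(p)}\nu\ge a(p)^2/k$, and *light* otherwise. The constant $k$ is chosen below.

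*Step 1: light centres.* We claim that there is $M=M(\varepsilon)$ with the following property. For every large $\Lambda$, if $k$ is large enough, each light centre $p$ can be assigned a centre $p'$ with
$$d(p,p')\le Ca(p),\qquad a(p')\le2a(p)/\Lambda,$$
so that the assignment is at most $M$-to-one.

Consider a normalized limit at centres that are light for $k\to\infty$. It has $\nu\equiv0$. So it is intrinsically flat and is immersed into a plane or an elastic cylinder. Since $|A|\le1$ on the unit ball, the curvature of this cylinder has an absolute bound. Hence, for large $\Lambda$, no point of the limit with $a=1/\Lambda$ is good.

If $a\ge a(p)/\Lambda$ on $B_{3a(p)/\varepsilon}(p)$ along the sequence, then the limit contains a full ball of radius $3/\varepsilon$. It is nonflat by (G1), so $p$ is eventually good, which is false. Thus, for large $k$, a point $y$ nearest to $p$ with $a(y)=a(p)/\Lambda$ satisfies $d(p,y)\le3a(p)/\varepsilon$. This point lies at bounded $\hat d$-distance from $p$, so it is bad by the previous paragraph. Let $p'$ be a centre with $\hat d(y,p')<1/10$.

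To bound the multiplicity, suppose that $p_1,\dots,p_{M+1}$ share the same $p'$ for a sequence $k\to\infty$. Scale to $a(p')=1/\Lambda$, so that $0.9\le a(p_i)\le1.2$, and pass to a flat limit. Put
$$r_i=d(p_i,y_i)+a(y_i)/2\in[1/2,4/\varepsilon].$$
The ball $B_{r_i}(p_i)$ contains $p'$. It is relatively compact, since $a\ge a(y_i)/2$ on it.

By flatness, $p_i=\exp_{p'}v_i$ with $|v_i|<r_i$, and $\exp_{p'}$ is defined and locally isometric on the disc of radius $r_i$ about $v_i$. The separation of the centres forces $|v_i-v_j|\ge1/20$ for $i\ne j$. This is impossible if $M(\varepsilon)$ is large, which proves the claim.

Fix $\Lambda$ with $2M\le(\Lambda/2)^{1/2}$, and then fix $k$. By completeness, iterating the assignment leads from any centre $p$ to a heavy centre $q$ with $d(p,q)\le Ca(p)$. At most $M^j$ centres reach $q$ in $j$ steps, and they have $a\ge(\Lambda/2)^ja(q)$. Therefore
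$$\sum_{p\to q}\frac1{a(p)}\le\frac2{a(q)},\qquad \#\{p\to q:a(p)\le r\}\le\Big(\frac r{a(q)}\Big)^{1/2}. \tag{10}$$

*Step 2: heavy centres.* By (G2) and bounded overlap, for any ball $B$ of radius $R\ge r$,
$$\#\{q\in B\text{ heavy}:r\le a(q)\le2r\}\le C(R/r)^2. \tag{11}$$

From a non-terminal centre we can move a bounded $\hat d$-distance to a centre where $a$ is at most $0.6$ times as large. Iterating assigns to each heavy $q$ a terminal centre $q_*$ with $a(q_*)\le a(q)$ and $d(q,q_*)\le Ca(q)$. By (11), each $q_*$ receives boundedly many $q$ from each dyadic range of $a$. Since $a\le2R$ on $B_R(o)$, this and (10) give
$$m(R)\le Cm_*(CR). \tag{12}$$

Next, sum the second inequality of (10) over heavy centres, treating $a(q)\le r$ and $a(q)>r$ separately. By (11),
$$N(R)\le C(Rr)^{1/2}m(CR)+C(R/r)^{5/2}.$$
Scale to $a(o)=1$, so that $m\ge1$, and take $r=R^{4/5}$. Together with (9) and (12), this yields
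$$m(R)\le C\eta\,m(CR)+C_\eta R^{-1/10}m(C_\eta R), \tag{13}$$
where $C$ is independent of $\eta$.

*Step 3: choice of scale.* Let $T$ be large. By completeness, we can choose $o$ so that every centre in $B_{Ta(o)}(o)$ has $a\ge a(o)/2$. Scale to $a(o)=1$. By (10) and (11),
$$1\le m(R)\le CR^2\qquad(1\le R\le T/C).$$

Choose $R\in[T^{1/10},T/C]$ at which $m(R)/R^3$ is at least half its supremum over this interval. Then $R\le CT^{3/10}$, and $m(tR)\le2t^3m(R)$ for $1\le t\le T^{1/2}$. Now (13) gives $1\le C\eta+C_\eta R^{-1/10}$. Taking $\eta$ small and then $T$ large is a contradiction. ∎

**Corollary 8.** *If $\Sigma\in\mathcal G$ is complete, then $Z\neq\emptyset$ and $n$ is not constant on $Z$.*

*Proof.* By (G1) and Lemma 1, $H$ changes sign. Suppose $n=e$ on $Z$. Near a good point there are nodal points with almost opposite normals, so every point is bad.

For some $J$, every $J$-terminal point $p$ satisfies
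$$\int_{Z\cap\hat B_J(p)}|\nabla H|\,ds\ge\frac1{Ja(p)}.$$
Otherwise a normalized limit as $J\to\infty$ would have $a\ge1/2$ and no regular zero of $H$, contradicting (G1) and Lemma 1.

Apply (3) to a cutoff equal to $1$ on $B_{CR}(o)$, supported in $B_{2CR}(o)$, and with gradient at most $1/R$. Since $|V_e|\le Ca^{-2}$ and every point is bad,
$$m_*(R)\le\frac CR\int_{B_{2CR}(o)}a^{-2}\le C'N(C'R)/R.$$
This contradicts Lemma 7. ∎

## 5. Limits without crossing flux

**Proposition 9.** *Let $\Sigma\in\mathcal G$ have $\mu=0$, and suppose that all points with $a<1/2$ are good. Then $\Sigma$ is a complete elastic cylinder.*

*Proof.* Either $\Sigma$ has a good point or $\inf a>0$. In both cases $H\not\equiv0$, by Lemma 1 in the second. By Lemma 2(c), $Z$ is a disjoint union of fluxless curves.

**Step 1: $\inf a>0$.**

Otherwise, choose a nodal point where $a$ is very small. Let $\Gamma$ be its nodal curve, and let $\Pi'$ be the plane of a neighbour. While $\Gamma$ stays good, the width $w=\operatorname{dist}(x,\Pi')$ is comparable to $a$, and it is monotone by Lemma 2(a). So, in a direction in which $w$ does not increase, $\Gamma$ remains good for all $t\ge0$.

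*Suppose the two planes are parallel.* Then $w$ is constant, so $\Gamma$ is good for all $t\in\mathbb R$. It is straight by Lemma 4. By Lemma 2(b), the strip on its other side is congruent to the first. Repeat this with the neighbours. The union of the resulting closed strips is open and closed in $\Sigma$, and $a\asymp w$ on it. This contradicts $\inf a=0$.

*Suppose the planes are not parallel.* Take a normalized limit $\Sigma'$ along $\Gamma$ as $t\to\infty$. The angle between the planes is preserved. By Lemma 4, the limit arc is a horizontal ray, along which the width is not constant. Hence $w\to0$ along $\Gamma$, and so every point of $\Sigma'$ is good.

By Lemma 4, the limit strip is bounded by two horizontal rays from one point, which we take as origin. Successive half-turns give consecutive nodal domains $\Omega_j$, $j\in\mathbb Z$, each bounded by two such rays. By Lemmas 4 and 2(b), $S_{Y_0}$ changes by the same nonzero amount across each $\Omega_j$. By (G3), the $\Omega_j$ are therefore pairwise distinct.

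These half-turns preserve $\nu$ and $|x|$. So the integrals $\int_{\Omega_j\cap\{|x|<1\}}\nu$ all have the same value. This value is positive, by the local form $br^3$ near a horizontal fluxless curve. This contradicts (G2).

Thus $\Sigma$ is complete and nonflat, with bounded curvature. If $\nu\equiv0$, it is an elastic cylinder. We may therefore assume that $\{\nu>0\}$ is dense.

**Step 2: the nodal curves lie in distinct parallel planes.**

By Lemma 2 and analyticity, each nodal curve $\Gamma$ projects bijectively onto an open segment, ray or line. Call this its *chord*. Both ends of $\Gamma$ diverge in $\Sigma$. We use the following separation principle.

> **(S)** Let $c$ be a properly embedded topological line in $\mathbb R^2$, and let $\beta$ be a compact path in $\Sigma$. Suppose every compact subarc of $c$ is a uniform limit of projections of paths in $\Sigma$ disjoint from $\beta$. Then the endpoints of $\pi\circ\beta$ do not lie in different components of $\mathbb R^2\setminus c$.

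Indeed, otherwise $\pi\circ\beta$ has odd intersection number with a long subarc of $c$. This persists under small uniform perturbations, contradicting (G2).

Suppose the chord of $\Gamma$ has an endpoint, and let $p_k$ diverge along the corresponding end of $\Gamma$. For each $R$, the balls $B_R(p_k)$ leave every compact set and project into a fixed disc. By (G2), $\int_{B_R(p_k)}\nu\to0$. So vertical translates of $\Sigma$, based at $p_k$, subconverge to a complete vertical cylinder over a curve $\gamma\subset\overline{\pi(\Sigma)}$.

The curve $\gamma$ is a line or an elastica. It is tangent to the chord at the endpoint and has zero curvature there. By (S), $\pi(\Sigma)$ lies on one closed side of $\gamma$. Since $\Sigma$ has points on both sides of the plane $\Pi$ of $\Gamma$, the curve $\gamma$ is not a line. It is therefore an elastica with axis perpendicular to the chord.

We claim that *each component of $\Sigma\setminus\Gamma$ lies on one closed side of $\Pi$*. Write the chord as $\{0\}\times(b_-,b_+)$. The elasticae at its endpoints are graphs $x_2=G_\pm(x_1)$ with $G_\pm(0)=b_\pm$. If $b_\pm$ is infinite, put $G_\pm=\pm\infty$. Points with $\nu>0$ project into $\{G_-<x_2<G_+\}$.

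Let $c$ consist of the left half of the graph of $G_-$, the chord, and the right half of the graph of $G_+$, omitting absent pieces. This curve separates the parts $x_1<0$ and $x_1>0$ of $\{G_-<x_2<G_+\}$. It satisfies (S) for every path in $\Sigma\setminus\Gamma$: use a long arc of $\Gamma$, extended by almost horizontal arcs at its far ends. The claim follows from the density of $\{\nu>0\}$.

Suppose two nodal curves have nonparallel planes. Each curve lies on one side of the other's plane, so both chords have endpoints. The two resulting elasticae have nonparallel axes, yet one lies on a closed side of the other. This is impossible. Nor can two nodal curves share a plane, by the claim and Lemma 2(a). This completes Step 2.

Take the planes normal to $e_1$. By the claim, a nodal domain has at most two boundary curves. By Corollary 8, there are at least two nodal curves. So some nodal domain $\Omega$ has exactly two boundary curves, and it lies in the slab between their planes. Put $d=\operatorname{dist}(\cdot,\partial\Omega)$ on $\Omega$.

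**Step 3: a Harnack obstruction.**

> **(H)** A complete Willmore surface with $\nu\ge0$ cannot contain points $y_j$, for all large $j$, such that $H\ne0$ and $|x_1|\le C$ on $B_{2^j}(y_j)$, and $\operatorname{dist}(y_{j-1},y_j)\le(1+o(1))2^{j-1}$.

Rescale these balls to unit radius. By Lemma 1 and the bound on $x_1$, they converge locally smoothly to a flat disc normal to $e_1$. By Harnack's inequality, $H/H(y_j)$ subconverges to a positive harmonic function on the disc. Hence
$$|H(y_{j-1})|\le(3+o(1))|H(y_j)|,$$
and so $4^j|H(y_j)|\to\infty$. On the other hand, testing $\Delta x_1=2Hn_1$ with a cutoff on $B_{2^{j-1}}(y_j)$ gives $4^j|H(y_j)|\le C$. This proves (H).

The same rescaling shows that $|n_1|\to1$ in $\Omega$ as $d\to\infty$.

**Step 4: a component of the conformal Gauss map vanishes.**

Both $Y_2$ and $Y_3$ vanish on $\partial\Omega$. So there is a unit vector $e\perp e_1$ for which $S=S_{Y_e}$ can be normalized to vanish on both boundary curves. By (2) and Lemma 1,
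$$|\nabla S|\le C(1+d)^{-2}\quad\text{on }\Omega. \tag{14}$$
Thus $S$ is bounded on $\Omega$.

Suppose $M=\sup_\Omega S>0$, and choose $p_k\in\Omega$ with $S(p_k)\to M$. Take a limit of translates of $\Sigma$, based at boundary points nearest to $p_k$. In the limit, $S=0$ at the base point.

If $d(p_k)$ stays bounded, then $S$ attains the maximum $M$ at the centre of a ball whose boundary contains the base point. Since $S$ is nonconstant, $H\not\equiv0$. As $H$ does not change sign in this ball, it has no zero there. The strong maximum principle for (1) gives a contradiction.

If $d(p_k)\to\infty$, the minimizing segments converge to a ray $c(r)$, and $S(c(r))\to M$ by (14). Again $H\not\equiv0$. So $H\neq0$ on every ball $B_r(c(r))$, and these balls lie in a fixed slab. This contradicts (H).

The same argument applies to $-S$, so $S\equiv0$. Thus $Y_e$ is a multiple of $H$. After a translation,
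$$n_e=-Hx_e\quad\text{on }\Sigma. \tag{15}$$

**Step 5: translation invariance.**

On a nodal curve, $\nabla n_e=0$ and $\nabla H\neq0$, so (15) gives $x_e=0$. The nodal curves are thus straight lines, with a common direction $\tau\perp e,e_1$. They are not vertical, so we may choose the sign of $e$ with $e\cdot e_3>0$.

The local isometry $\sigma$ of Lemma 2(b) extends to the complete analytic universal cover. There,
$$0\le\nu+\nu\circ\sigma=2(e\cdot e_3)\,n_e.$$
By (15), $x_e$ does not change sign in $\Omega$. At a zero of $x_e$ we would have $n_e=0$, hence $|\nabla x_e|=1$. So $x_e\ne0$ in $\Omega$.

The function $d$ is bounded. Indeed, $d\ge|x_e|$, and $|\nabla x_e|\to1$ as $d\to\infty$. A gradient line of $|x_e|$ starting where $d$ is very large would therefore continue forever, with $|x_e|\to\infty$. Its points with $|x_e|=2^j$ would contradict (H). Since $\partial\Omega$ consists of two straight lines and the curvature is bounded, $\overline\Omega\cap\{|x_\tau|\le R\}$ is compact and has area $O(R)$.

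Put $\psi=n_\tau/x_e$. It extends smoothly to $\partial\Omega$ and vanishes there. It is also bounded. Indeed, $|n_\tau|\le Cd$. Moreover $d\le C|x_e|$, because $d$ is bounded and (15) gives $|\nabla x_e|\ge1/2$ wherever $|x_e|$ is small.

From (15) we compute
$$\nabla H=\mathring A\nabla x_e/x_e,\qquad \Delta(1/x_e)=2/x_e^3,\qquad \nabla x_e\cdot\nabla x_\tau=Hx_en_\tau.$$
Together with $\Delta n_\tau=-2\nabla H\cdot\nabla x_\tau-|A|^2n_\tau$, these give $L\psi=2\psi/x_e^2$.

Since $|H|$ is a positive solution of $Lf=0$ on $\Omega$, the Dirichlet form of $-L$ is nonnegative there. Test it with $\phi\psi$, where $\phi$ is a standard cutoff in $x_\tau$ at scale $R$:
$$2\int_\Omega\frac{\phi^2\psi^2}{x_e^2}\le\int_\Omega\psi^2|\nabla\phi|^2\le\frac CR.$$
Thus $n_\tau=0$ on $\Omega$, and hence on $\Sigma$. So $\Sigma$ is a complete nonflat Willmore cylinder, that is, an elastic cylinder. ∎

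## 6. Proof of Theorem B

Assume that $\Sigma$ is not a plane. Then $\Sigma\in\mathcal G$, and $H\not\equiv0$ by Lemma 1.

Suppose first that every point is good. Each nodal curve is then a good arc over $\mathbb R$. Proposition 6, applied in both directions, gives $D\equiv0$. By (8), $\mu=0$, and Proposition 9 finishes the proof.

It remains to exclude bad points. Suppose there are some. We will prove (9), contradicting Lemma 7.

**Terminal points carry flux.** There is $J$ such that every $J$-terminal point $p$ satisfies
$$\mu(\hat B_J(p))\ge\frac1{Ja(p)}. \tag{16}$$
Otherwise, take a normalized limit of counterexamples as $J\to\infty$. It has $\mu=0$, and all its points with $a<1/2$ are good. By Proposition 9 it is an elastic cylinder. The base points are then eventually good, a contradiction.

**The test function.** Let $\rho$ be the $\hat d$-distance to the bad set. A good point $y\notin Z$ lies in a local strip between two nodal arcs. Let $P_1(y)$ and $P_2(y)$ be the feet of the perpendicular geodesics from $y$ to these arcs, in either order. These maps have bounded derivatives, and $\hat d(y,P_i(y))\le b$ for an absolute constant $b$. Put
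$$\rho_1=J+b,\qquad\rho_2=\rho_1+b+1.$$
Let $\chi$ be the function of $\rho$ that equals $1$ for $\rho\le\rho_1$, equals $0$ for $\rho\ge\rho_1+1$, and is linear in between.

Given $\eta>0$, take $\ell$ from Proposition 6. Define $\xi:Z\to[0,1]$ by $\xi=1$ where $\rho\le\rho_2$, and as follows on each component of $Z'=Z\cap\{\rho>\rho_2\}$.

- If it has no endpoint, put $\xi=0$.
- If it has endpoints and $\hat g$-length at most $\ell+2$, put $\xi=1$.
- Otherwise put $\xi=(1-t)_+$, where $t$ is $\hat g$-arclength from the nearest endpoint.

Fix a centre $o$ and $R\ge a(o)$. Choose a cutoff $\zeta$ with values in $[0,1]$ and $|\nabla\zeta|\le1/R$, supported in $B_{CR}(o)$, and equal to $1$ on $\hat B_J(p)$ for every centre $p\in B_R(o)$. On $\Sigma\setminus Z$ define
$$\Phi=\chi\zeta+\tfrac12(1-\chi)\sum_{i=1}^2(\xi\zeta)\circ P_i.$$
This function is nonnegative and admissible in (3). By (16) and bounded overlap,
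$$c\,m_*(R)\le-\int_\Sigma\operatorname{sgn}(H)\,V_{e_3}\cdot\nabla\Phi. \tag{17}$$

**Reduction to the nodal curves.** Where $\nabla\chi\neq0$, we have $\xi\circ P_i=1$ and $|\zeta-\zeta\circ P_i|\le Ca/R$. Where $P_i\notin Z'$, we have $|\nabla((\xi\zeta)\circ P_i)|\le C/R$ almost everywhere. Where $P_i\in Z'$, we have $\chi=0$. Consequently
$$\nabla\Phi=\tfrac12\sum_i\mathbf 1_{\{P_i\in Z'\}}\nabla\big((\xi\zeta)\circ P_i\big)+E,$$
where $|E|\le C/R$ and $E$ is supported in $\{\rho\le\rho_2+b\}\cap B_{CR}(o)$. Since $|V_{e_3}|\le Ca^{-2}$, the term $E$ contributes at most $CN(CR)/R$ to (17).

The fibres of the maps $P_i$ are the halves of the cross-sections. The coarea formula therefore gives
$$c\,m_*(R)\le-\frac12\int_{Z'}D\,d(\xi\zeta)+\frac CRN(CR). \tag{18}$$
The integral does not depend on the orientations chosen for the arcs.

**The two remaining terms.** The nodal set in the good region has bounded $\hat g$-length in each $\hat g$-ball of fixed radius.

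The form $d\xi$ is supported on the end intervals $0\le t\le1$ of long components, where $d\xi=-dt$. From each point of such an interval, the arc remains good for a further length $\ell$. Proposition 6 gives $D\le\eta/a$ there. These intervals lie in $\{\rho\le\rho_2+1\}$, so
$$-\int_{Z'}D\zeta\,d\xi\le C\eta\,m(CR),$$
with $C$ independent of $\eta$.

Finally, $\xi$ is supported in $\{\rho\le\rho_2+\ell+2\}$, and $|D|\,|d\zeta|\le CR^{-1}dt$ by (8). Hence
$$\Big|\int_{Z'}D\xi\,d\zeta\Big|\le C_\eta N(C_\eta R)/R.$$

Inserting these bounds in (18) and renaming $\eta$ proves (9). This contradicts Lemma 7. So there are no bad points, and Theorems B and A follow. ∎

## References

[Br] R. Bryant, *A duality theorem for Willmore surfaces*, J. Differential Geom. 20 (1984), 23–53.

[CL] J. Chen and T. Lamm, *A Bernstein type theorem for entire Willmore graphs*, J. Geom. Anal. 23 (2013), 456–469.

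[CLi] J. Chen and Y. Li, *Radially symmetric solutions to the graphic Willmore surface equation*, arXiv:1410.5547.

[FS] D. Fischer-Colbrie and R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980), 199–211.

[Li] Y. Li, *Some remarks on Willmore surfaces embedded in $\mathbb R^3$*, J. Geom. Anal. 26 (2016), 2411–2424.

[LM] T. Lamm and J. Metzger, *Minimizers of the Willmore functional with a small area constraint*, arXiv:1201.1887.

[LS] Y. Luo and J. Sun, *Remarks on a Bernstein type theorem for entire Willmore graphs in $\mathbb R^3$*, J. Geom. Anal. 24 (2014), 1613–1618.

[LY] Y. Li and H. Yin, *On the ends of Willmore surfaces with curvature decay*, arXiv:2606.01534.

[MM] N. Marque and D. Martino, *Some global properties of umbilic points of Willmore immersions in the 3-sphere*, arXiv:2506.10720.

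[Os] R. Osserman, *Proof of a conjecture of Nirenberg*, Comm. Pure Appl. Math. 12 (1959), 229–232.

[Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Ri] T. Rivière, *Analysis aspects of Willmore surfaces*, Invent. Math. 174 (2008), 1–45.

[Wu] Y. Wu, *Classification of Willmore surfaces with vanishing Gaussian curvature*, arXiv:2210.15992.
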